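\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}

\newtheorem{dfn}{Definition}[section]
\newtheorem{thm}[dfn]{Theorem}
\newtheorem{lem}[dfn]{Lemma}
\newtheorem{prop}[dfn]{Proposition}
\newtheorem{prob}[dfn]{Problem}
\newtheorem{ass}{Assumption}
\newtheorem{cond}[ass]{Condition}
\numberwithin{equation}{section}

\def\C{\mathbb{C}}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\F{\mathbb{F}}
\def\cO{\mathcal{O}}
\def\cP{\mathcal{P}}
\def\fn{\mathfrak{n}}
\def\fl{\mathfrak{l}}
\def\fp{\mathfrak{p}}
\def\fP{\mathfrak{P}}
\def\1{\mathbf{1}}
\def\tors{\mathrm{tors}}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title{Linear independence of conjugate Heegner points of prime conductor on some elliptic curves}
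\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
In this paper, we study the Galois conjugates of a Heegner point of prime conductor $p$.
For an explicit infinite family of elliptic curves, we show that these conjugates are linearly independent for infinitely many $p$.
For such $p$, every twist of the $L$-function by a character of the ring class field has a simple zero at the center, and the Mordell--Weil rank over this field is exactly its degree over the imaginary quadratic field.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $E$ be an elliptic curve over $\Q$ of conductor $N$, and let $K$ be an imaginary quadratic field of discriminant $D$ in which all primes dividing $N$ split.
For $c$ prime to $N$, we write $K[c]$ for the ring class field of conductor $c$ and $y_c\in E(K[c])$ for a Heegner point of conductor $c$.
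For every character $\chi$ of $\Gal(K[c]/K)$, the root number of $L(E/K,\chi,s)$ is $-1$.
Thus the Birch and Swinnerton-Dyer conjecture predicts
\begin{equation}\label{eq:lower}
\rank E(K[c])\geq [K[c]:K],
\end{equation}
and one expects that equality usually holds, with the conjugates of $y_c$ as a basis of $E(K[c])\otimes\Q$.

In the vertical direction, where $c$ runs over the powers of a fixed prime, the generic non-triviality of Heegner points was conjectured by Mazur and proved by Cornut \cite{Cornut} and Vatsal \cite{Vatsal}.
Less is known in the horizontal direction.
When $c=1$ and $K$ varies, Templier \cite{Templier} bounded the rank from below by a small power of $|D|$; see also Burungale and Tian \cite{BT}.
The independence theorems of Rosen and Silverman \cite{RS}, Buium and Poonen \cite{BP}, and Pila and Tsimerman \cite{PT} concern Heegner points attached to different fields, or a fixed number of Heegner points.
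None of these results gives the independence of a whole Galois orbit of growing size.
The basic horizontal question is the following.

\begin{prob}\label{prob}
Suppose that $L'(E/K,1)\neq 0$ and that $K$ has class number one.
Are there infinitely many primes $p$ such that the conjugates of $y_p$ over $K$ are linearly independent, so that equality holds in \eqref{eq:lower} for $c=p$?
\end{prob}

To our knowledge, the answer was not known for any pair $(E,K)$.
Our first theorem gives an affirmative answer for infinitely many pairs.

\begin{thm}\label{thm:1}
Let $K=\Q(\sqrt{-7})$. Let $n$ be either $1$ or a prime with $n\equiv 3 \bmod 8$ and $\left(\frac{n}{7}\right)=1$, and let $E$ be the curve $y^2=x^3-n^2x$.
Then there are $\gg X/(\log X)^2$ primes $p\leq X$, split in $K$, such that the $p-1$ conjugates of $y_p$ over $K$ are linearly independent.
For each of these primes, $L(E/K,\chi,s)$ has a simple zero at $s=1$ for every character $\chi$ of $\Gal(K[p]/K)$, we have
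\[
\rank E(K[p])=\ord_{s=1}L(E/K[p],s)=p-1,
\]
and the Tate--Shafarevich group of $E$ over $K[p]$ is finite.
\end{thm}

Many more curves can be treated after passing to a subfield of index two.
Suppose that $K$ has class number one and $D<-4$.
For an odd prime $p$ split in $K$, the extension $K[p]/K$ is cyclic of degree $p-1$.
We denote by $K[p]^\circ$ its subextension of degree $(p-1)/2$, and by $y_p^\circ$ the trace of $y_p$ to $K[p]^\circ$.

\begin{thm}\label{thm:2}
Let $K$ have class number one and $D<-4$.
Let $E$ be an elliptic curve over $\Q$ with complex multiplication such that all primes dividing $N$ split in $K$ and $L'(E/K,1)\neq0$.
Then there are $\gg X/(\log X)^2$ primes $p\leq X$, split in $K$, such that the conjugates of $y_p^\circ$ over $K$ are linearly independent and $\rank E(K[p]^\circ)=(p-1)/2$.
\end{thm}

\begin{thm}\label{thm:3}
Let $K$ have class number one and $D<-4$, and let $E_0$ be any elliptic curve over $\Q$.
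Consider the quadratic twists $E$ of $E_0$ whose bad primes split in $K$ and which satisfy $L'(E/K,1)\neq0$.
For all of them, with at most two exceptions, there are infinitely many primes $p$, split in $K$, such that the conjugates of $y_p^\circ$ over $K$ are linearly independent and $\rank E(K[p]^\circ)=(p-1)/2$.
\end{thm}

We do not solve Problem \ref{prob} for all pairs $(E,K)$. In particular, we cannot remove the two possible exceptions in Theorem \ref{thm:3}.
Also, the set of primes that we construct has density zero.

Let us outline the proofs.
For a character $\chi$ of $G=\Gal(K[p]/K)$, put
\[
y_p(\chi)=\sum_{\sigma\in G}\chi(\sigma)^{-1}y_p^\sigma .
\]
The conjugates of $y_p$ are independent exactly when none of these sums vanishes.
We prove the non-vanishing of each sum by a congruence.
By a sieve theorem of Heath-Brown \cite{HB86}, we may take $p=2m+1$, where $m$ is a prime or a product of two primes larger than $m^{\alpha}$, with $\alpha>1/4$.
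Then there are only three kinds of characters.

\begin{enumerate}
\item The trivial character $\1$ and the quadratic character $\eta$.
We have $y_p(\1)=(a_p-2)y_1$.
For the curves in Theorem \ref{thm:1}, the congruences of Tian, Yuan and Zhang \cite{TYZ} reduce the non-vanishing of $y_p(\eta)$ to genus theory.
It matters that this works for \emph{every} prime in a progression, since the sieve produces a sparse set.

\item Characters of order $q$ or $2q$, where $q$ is a prime factor of $m$. Here we use
\[
y_p(\chi)\equiv y_p(\chi^q) \mod (1-\zeta_q).
\]
We must therefore show that $y_p(\1)$ and $y_p(\eta)$ are not divisible by $q$.

\item Characters of order $m$ or $2m$, with $m$ composite.
Vanishing would give a linear relation among the images of four conjugate CM points, and a congruence at a prime above $p$ excludes such a relation.
\end{enumerate}

The main difficulty lies in (2).
The index of $y_p(\eta)$ in the relevant group of rank one can be about $p^{1/2}$, which may exceed $q$.
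We show that this index is essentially a product of two integers, each of size at most $p^{1/4+\varepsilon}$ for most $p$.
The inequality $\alpha>1/4$ then prevents $q$ from dividing either factor.

Several of these ideas have earlier sources.
The analogue of the congruence in (2) for Dirichlet twists of prime order was used by Fearnley, Kisilevsky and Kuwata \cite{FKK}; see Fischer and Nordentoft \cite{FN} for recent developments.
The comparison of two Heegner points behind our factorization is in the spirit of Gross, Kohnen and Zagier \cite{GKZ}.
The use of primes with $p-1$ almost prime, leading to statements with boundedly many exceptions, comes from the work of Gupta and Murty \cite{GM} and Heath-Brown \cite{HB86} on primitive roots.

The plan of the paper is the following.
In \S\ref{sec:2} we fix the setting and choose the primes.
In \S\ref{sec:3} we collect known results on $L$-values.
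The congruences for (2) and (3) are proved in \S\ref{sec:4}, and the index of $y_p(\eta)$ is studied in \S\ref{sec:5}.
Theorem \ref{thm:1} is proved in \S\ref{sec:6}, and Theorems \ref{thm:2} and \ref{thm:3} in \S\ref{sec:7}.

\section{Preliminaries}\label{sec:2}

For a fundamental discriminant $d$, we write $\chi_d$ for the Kronecker character and $E^{(d)}$ for the quadratic twist of $E$.
We put $a_p=p+1-\#E(\F_p)$ for $p\nmid N$.
Implied constants, and the meaning of ``large'', may depend on $E$, on $K$ and on the progression containing $p$.

\subsection{The curve $E$ and the field $K$}

Fix a non-constant morphism $\varphi\colon X_0(N)\to E$ over $\Q$ with $\varphi(\infty)=O$, and let $f$ be the newform of $E$.
The following two assumptions are in force unless we say otherwise.

\begin{ass}\label{ass1}
Every prime dividing $N$ splits in $K$, and $D<-4$.
\end{ass}

\begin{ass}\label{ass2}
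$K$ has class number one.
\end{ass}

Thus $K=\Q(\sqrt{-\ell})$ with $\ell\in\{2,7,11,19,43,67,163\}$, and $\ell\nmid N$.
We put $\fl=\sqrt{-\ell}\,\cO_K$, and fix an ideal $\fn$ with $\cO_K/\fn\cong\Z/N\Z$.

\subsection{Ring class fields}\label{sec:ring}

Let $\cO_c=\Z+c\,\cO_K$, and let $p\nmid 2N$ be a prime which splits in $K$ as $\fp\bar\fp$.
By class field theory,
\[
G=\Gal(K[p]/K)\cong\Pic(\cO_p)\cong(\cO_K/p)^\times/(\Z/p)^\times\cong\F_p^\times,
\]
where the last map sends $a$ to $a/\bar a \bmod \fp$.
The prime $\fp$ is totally ramified in $K[p]$.
Since $\sqrt{-\ell}$ maps to $-1$, the class of $\fl\cap\cO_p$ corresponds to the element $\iota\in G$ of order two.
We write $\eta$ for the quadratic character of $G$.
If $p\equiv3\bmod4$, then $\eta$ cuts out $K(\sqrt{-p})$.

\begin{lem}\label{lem:torsion}
The order of $E(K[p])_\tors$ divides a positive integer $t_E$ independent of $p$.
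\end{lem}

\begin{proof}
Fix an odd prime $r\nmid N$ which is inert in $K$.
The ideal $r\cO_K$ splits completely in $K[p]$.
Hence reduction embeds $E(K[p])_\tors$ into $E(\F_{r^2})$.
\end{proof}

\subsection{Heegner points}

For $c$ prime to $N$, set $A_c=\C/\cO_c$ and
\[
x_c=(A_c,A_c[\fn\cap\cO_c])\in X_0(N)(K[c]),\qquad y_c=\varphi(x_c).
\]
For a character $\chi$ of $\Gal(K[c]/K)$, let
\[
y_c(\chi)=\sum_{\sigma}\chi(\sigma)^{-1}y_c^\sigma\in E(K[c])\otimes\C .
\]
When $\chi^2=\1$, the same sum also defines a point of $E(K[c])$, and we keep the notation.
The assertion $y_c(\chi)\neq0$ always refers to $E(K[c])\otimes\C$.
These definitions do not require Assumption \ref{ass2}.

For $p$ as in \S\ref{sec:ring}, the Hecke divisor $T_px_1$ consists of the $p-1$ conjugates of $x_p$ and of $x_1$ taken twice; cf.\ \cite{Gross}.
Therefore
\begin{equation}\label{eq:trace}
y_p(\1)=(a_p-2)\,y_1 .
\end{equation}

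\subsection{The choice of primes}

\begin{dfn}
A pair $(u,v)$ of coprime positive integers is \emph{admissible} if $v$ is divisible by $16$ and by every prime factor of $ND$, and
\[
u\equiv3\bmod4,\qquad \gcd\left(\tfrac{u-1}{2},v\right)=1,\qquad \chi_D(u)=1 .
\]
\end{dfn}

If $(u,v)$ is admissible, every prime $p\equiv u\bmod v$ is split in $K$, prime to $N$, and congruent to $3$ modulo $4$.
The next result is a special case of \cite[Lemma 1]{HB86}.

\begin{thm}[Heath-Brown]\label{thm:HB}
Let $(u,v)$ be admissible.
There are constants $\alpha\in(\frac14,\frac12]$ and $\delta>0$ with the following property.
Let $\cP(u,v)$ be the set of primes $p\equiv u\bmod v$ such that $m=(p-1)/2$ is either a prime, or a product $q_1q_2$ of two primes with $m^{\alpha}\leq q_1\leq m^{1/2-\delta}$.
Then
\[
\#\{p\in\cP(u,v)\mid p\leq X\}\gg \frac{X}{(\log X)^2}.
\]
\end{thm}

For $p\in\cP(u,v)$, every prime factor of $m$ is at least $m^\alpha$.
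In particular, when $p$ is large, $m$ is coprime to any non-zero integer fixed in advance.

\section{Heegner points and $L$-values}\label{sec:3}

\subsection{Heights and ranks}

Assumption \ref{ass2} is not needed in this subsection.
Let $\hat h$ be the absolute N\'eron--Tate height on $E(\overline\Q)$, extended to a Hermitian form on $E(\overline{\Q})\otimes\C$.
We use the Gross--Zagier formula \cite{GZ} in the generality given by Cai, Shu and Tian \cite[Theorem 1.1]{CST}.

\begin{thm}[Gross--Zagier, Cai--Shu--Tian]\label{thm:GZ}
There is a constant $C>0$, depending only on $E$ and $\varphi$, such that for every $K$ satisfying Assumption \ref{ass1} and every ring class character $\chi$ of $K$ of exact conductor $c$ prime to $N$,
\[
\hat h(y_c(\chi))=C\,c\sqrt{|D|}\;L'(E/K,\chi,1).
\]
\end{thm}

By Gross--Zagier and Kolyvagin \cite{Kolyvagin}, an elliptic curve over $\Q$ of analytic rank at most one has Mordell--Weil rank equal to its analytic rank.
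Kolyvagin's method was extended to ring class characters by Bertolini and Darmon \cite{BD}.
The following version, which allows complex multiplication, is a special case of the main theorem of Nekov\'a\v r \cite{Nekovar}.

\begin{thm}[Kolyvagin, Bertolini--Darmon, Nekov\'a\v r]\label{thm:Kol}
Let $K\subset H\subset K[c]$, and suppose that $E$ does not have complex multiplication by an imaginary quadratic subfield of $H$.
Let $\chi$ be a character of $\Gal(H/K)$ with $y_c(\chi)\neq0$.
Then the $\chi$-eigenspace of $E(H)\otimes\C$ has dimension one, and the $\chi$-part of the Tate--Shafarevich group of $E$ over $H$ is finite.
\end{thm}

The hypothesis on complex multiplication always holds for us.
Indeed, a prime ramified in the CM field of $E$ divides $N$, while $K[c]/\Q$ is unramified at the primes dividing $N$.

\subsection{Quadratic twists}

Let $d$ run over the fundamental discriminants prime to $N$.
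The root numbers satisfy
\begin{equation}\label{eq:sign}
w(E^{(d)})=w(E)\,\chi_d(-N).
\end{equation}
By the theory of modular symbols \cite{Manin}, for each choice of the sign of $d$ there is a real number $\Omega\neq0$ such that
\begin{equation}\label{eq:lambda}
\lambda(d):=\sqrt{|d|}\,L(E^{(d)},1)/\Omega\in\Z
\end{equation}
for all $d$ of that sign.
Finally, for every $\varepsilon>0$ we have
\begin{equation}\label{eq:moment}
\sum_{|d|\leq X}\left(|L(E^{(d)},1)|+|L'(E^{(d)},1)|\right)\ll_\varepsilon X^{1+\varepsilon}.
\end{equation}
This is a standard consequence of Heath-Brown's quadratic large sieve \cite{HB95}; cf.\ \cite{PP}.
Together with the approximate functional equation, the large sieve bounds $\sum_{|d|\le X}|L(E^{(d)},s)|^2$ by $O(X^{1+\varepsilon})$ on the circle $|s-1|=1/\log X$. Then \eqref{eq:moment} follows from Cauchy's formula and the Cauchy--Schwarz inequality.

\section{Congruences for Heegner points}\label{sec:4}

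In this section and the next, $(u,v)$ is admissible, $p\equiv u\bmod v$ is a prime, and $m=(p-1)/2$.
The group $G$ is cyclic of order $2m$, with $m$ odd.

\subsection{A congruence modulo a prime factor of $m$}

For $\psi\in\{\1,\eta\}$, let $K_\psi$ be the extension of $K$ cut out by $\psi$.

\begin{lem}\label{lem:modq}
Let $q$ be a prime factor of $m$ with $q\nmid t_E$.
Let $\chi$ be a character of $G$ of order $q$ or $2q$, and put $\psi=\chi^q$.
If $y_p(\chi)=0$, then the point $y_p(\psi)$ belongs to $qE(K_\psi)$.
\end{lem}

\begin{proof}
Let $\Lambda=E(K[p])/E(K[p])_\tors$.
The sum $y_p(\chi)$ lies in $\Lambda\otimes\Z[\zeta_q]$, which embeds in $\Lambda\otimes\C$.
Since $\chi\psi^{-1}$ takes values in the $q$-th roots of unity, we have $\chi\equiv\psi\bmod(1-\zeta_q)$.
Hence the image of $y_p(\chi)$ in
\[
\Lambda\otimes\Z[\zeta_q]/(1-\zeta_q)=\Lambda/q\Lambda
\]
is the class of $y_p(\psi)$.
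Suppose that $y_p(\chi)=0$.
Multiplication by $q$ is bijective on $E(K[p])_\tors$, so there is a unique $R\in E(K[p])$ with $qR=y_p(\psi)$.
By uniqueness, $R$ is fixed by $\ker\psi$.
\end{proof}

\subsection{A congruence at a prime above $p$}

Let $\pi_1,\pi_2\colon X_0(\ell N)\to X_0(N)$ be the degeneracy maps, induced by $z\mapsto z$ and $z\mapsto\ell z$, and set
\[
\varphi_\pm=\varphi\circ\pi_1\pm\varphi\circ\pi_2\colon X_0(\ell N)\to E .
\]
An invariant differential pulls back under $\varphi_\pm$ to a non-zero multiple of $(f(z)\pm\ell f(\ell z))\,dz$.
The first Fourier coefficient shows that $\varphi_\pm$ is not constant.

For $c\in\{1,p\}$, let $\tilde x_c=(A_c,A_c[\fn\fl\cap\cO_c])\in X_0(\ell N)(K[c])$.
By \S\ref{sec:ring} and the theory of complex multiplication, $\pi_1(\tilde x_p)=x_p$ and $\pi_2(\tilde x_p)=x_p^\iota$. Thus
\begin{equation}\label{eq:pm}
\varphi_\pm(\tilde x_p)=y_p\pm y_p^\iota .
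\end{equation}

Let $\fP$ be the prime of $K[p]$ above $\fp$, and let $F$ be the completion of $K[p]$ at $\fP$.
We use the same letter $\fP$ for the maximal ideal of its ring of integers.
The extension $F/\Q_p$ is totally and tamely ramified of degree $p-1$, with Galois group $G$.
Put $j_1=j(A_1)\in\Z$. Note that $j_1\neq0,1728$.

\begin{lem}\label{lem:ST}
For large $p$, the points $\tilde x_p$ and $\tilde x_1$ have the same reduction modulo $\fP$, and $j(A_p)-j_1$ is a uniformizer of $F$.
\end{lem}

\begin{proof}
Since $p$ splits in $K$, both $A_p$ and $A_1$ have ordinary reduction over a finite extension of $F$.
The natural isogeny $A_p\to A_1$ has degree $p$ and respects the level structures.
Up to isomorphism, its reduction is the Frobenius or the Verschiebung.
So one of the reductions of $\tilde x_p$ and $\tilde x_1$ is the Frobenius conjugate of the other.
The reduction of $\tilde x_1$ is rational over $\cO_K/\fp=\F_p$, and the first assertion follows.

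We now use Serre--Tate theory \cite[Theorem 2.1]{Katz}.
The deformation space of the reduction of $A_1$ over $W(\overline{\F}_p)$ is the formal multiplicative group, and its origin is the canonical lift $A_1$.
Let $\xi$ be the parameter of $A_p$.
The isogeny of degree $p$ to $A_1$ gives $\xi^p=1$, and $\xi\neq1$ because $A_p\not\cong A_1$.
For large $p$ we have $j_1\not\equiv0,1728\bmod p$, so $j-j_1$ is a coordinate on the deformation space which vanishes at the origin.
Therefore $j(A_p)-j_1$ has the same valuation as $\xi-1$, namely $1/(p-1)$ times that of $p$.
\end{proof}

\begin{prop}\label{prop:composite}
Let $p\in\cP(u,v)$ be large, with $m=q_1q_2$ composite.
Then $y_p(\chi)\neq0$ for every character $\chi$ of $G$ of order $m$ or $2m$.
\end{prop}

\begin{proof}
Let the sign $\pm$ be that of $\chi(\iota)$, and choose $\sigma_i\in G$ of order $q_i$.
The characters which do not kill
\[
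(\sigma_1-1)(\sigma_2-1)(1\pm\iota)\in\Z[G]
\]
are exactly those with the same order as $\chi$, that is, the Galois conjugates of $\chi$.
If $y_p(\chi)=0$, then the same holds for all these conjugates. In that case \eqref{eq:pm} shows that
\[
Q=(\sigma_1-1)(\sigma_2-1)\,\varphi_\pm(\tilde x_p)
\]
is a torsion point. We prove that it is not.

The function $t=j-j_1$ is a local parameter on $X_0(\ell N)$ at $\tilde x_1$.
Let $z$ be the usual parameter at $O$ on a fixed Weierstrass model of $E$ over $\Z$, and expand
\[
z\bigl(\varphi_\pm(\,\cdot\,)-\varphi_\pm(\tilde x_1)\bigr)=b_et^e+b_{e+1}t^{e+1}+\cdots\in K[[t]],\qquad e\geq1,\quad b_e\neq0 .
\]
This series is independent of $p$.
For large $p$, the map $\varphi_\pm$ extends to the smooth models over $\Z_p$, and $j$ is \'etale at the reduction of $\tilde x_1$.
Hence all the $b_i$ are $\fp$-integral, and the expansion is valid on the residue disc of $\tilde x_1$.
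We may also assume that $b_e$ is a $\fp$-adic unit and that $q_1,q_2>e$.

Let $\widehat E$ be the formal group of $E$.
By Lemma \ref{lem:ST}, the point $R=\varphi_\pm(\tilde x_p)-\varphi_\pm(\tilde x_1)$ lies in $\widehat E(\fP^e)$ and has non-zero image in
\[
\widehat E(\fP^e)/\widehat E(\fP^{e+1})\cong\fP^e/\fP^{e+1}.
\]
The group $G$ acts on this line by $\omega^e$, where $\omega\colon G\to\F_p^\times$ is the tame character, which is an isomorphism.
Since $\varphi_\pm(\tilde x_1)$ is fixed by $G$, we have $Q=(\sigma_1-1)(\sigma_2-1)R$. Therefore
\[
z(Q)\equiv(\omega(\sigma_1)^e-1)(\omega(\sigma_2)^e-1)\,z(R)\not\equiv0 \mod \fP^{e+1}.
\]
So $Q$ is a non-zero point of $\widehat E(\fP)$.
If it were torsion, its order would be divisible by $p$. This contradicts Lemma \ref{lem:torsion} when $p>t_E$.
\end{proof}

\subsection{Characters of odd order}

\begin{prop}\label{prop:odd}
Assume $L'(E/K,1)\neq0$.
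Let $p\in\cP(u,v)$ be large, and suppose that the smallest prime factor of $m$ does not divide $a_p-2$.
Then $y_p(\chi)\neq0$ for every character $\chi$ of $G$ of odd order.
\end{prop}

\begin{proof}
The hypothesis implies $a_p\neq2$.
If $m=q_1q_2$, then $q_2\geq m^{1/2+\delta}>2\sqrt p+2\geq|a_p-2|$.
Hence $a_p-2$ is coprime to $m$ in all cases.

By Theorem \ref{thm:GZ}, the point $y_1$ has infinite order, so $y_p(\1)\neq0$ by \eqref{eq:trace}.
Moreover, $y_1\in qE(K)$ for only finitely many primes $q$.
Thus, for large $p$ and each prime $q\mid m$, we have $y_p(\1)\notin qE(K)$.
Lemma \ref{lem:modq} gives the assertion for the characters of order $q$.
The remaining characters of odd order are covered by Proposition \ref{prop:composite}.
\end{proof}

\section{Characters of even order}\label{sec:5}

We have
\[
L(E/K,\eta,s)=L(E^{(-p)},s)\,L(E^{(-pD)},s).
\]
In this section we impose the following on the admissible pair $(u,v)$.

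\begin{cond}\label{cond}
For every prime $p\equiv u\bmod v$, the product $L(E^{(-p)},s)L(E^{(-pD)},s)$ has a simple zero at $s=1$.
\end{cond}

For each prime $r\mid N$, the value $\chi_{-p}(r)$ depends only on $p \bmod v$.
By \eqref{eq:sign}, the root numbers of the two factors are therefore independent of $p$.
So we can write $\{1,D\}=\{e_+,e_-\}$ in such a way that the discriminants $d_\pm(p)=-pe_\pm$ satisfy
\[
\ord_{s=1}L(E^{(d_+(p))},s)=0,\qquad \ord_{s=1}L(E^{(d_-(p))},s)=1
\]
for all $p\equiv u\bmod v$. We abbreviate
\[
L_+(p)=L(E^{(d_+(p))},1),\qquad L'_-(p)=L'(E^{(d_-(p))},1),\qquad \lambda_p=\lambda(d_+(p)).
\]
By \eqref{eq:lambda}, $\lambda_p$ is a non-zero integer.
We fix one prime $p_0\equiv u\bmod v$.

\subsection{The index of $y_p(\eta)$}

\begin{lem}\label{lem:index}
Assume Condition \ref{cond}.
Let $p\neq p_0$, and let $q$ be a prime not dividing $t_E\lambda_{p_0}$.
If $y_p(\eta)\in qE(K_\eta)$, then
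\[
q^2\ll\sqrt p\,\bigl(|L_+(p)|+|L'_-(p)|\bigr).
\]
\end{lem}

\begin{proof}
For a fundamental discriminant $d\neq1$, we identify $E^{(d)}(\Q)$ with the group of points of $E(\Q(\sqrt d))$ which are negated by conjugation.
The groups $E^{(d_+(p))}(\Q)$ and $E^{(d_+(p_0))}(\Q)$ are finite, and $E^{(d_-(p))}(\Q)$ has rank one.
Let $P$ generate the last group modulo torsion.
Since $P$ is a non-torsion point of degree at most two on the fixed curve $E$, Northcott's theorem gives
\begin{equation}\label{eq:northcott}
\hat h(P)\gg1 .
\end{equation}

Let $d$ be $d_+(p)$ or $d_+(p_0)$, and put $B=\Q(\sqrt d,\sqrt{d_-(p)})$.
Let $\gamma\in\Gal(B/\Q)$ negate both square roots, and let $\tau$ negate $\sqrt d$ only.
If $Y\in E(B)$ satisfies $Y^\gamma=-Y$, then $Y+Y^\tau\in E^{(d_-(p))}(\Q)$ and $Y-Y^\tau\in E^{(d)}(\Q)$.
Consequently
\begin{equation}\label{eq:line}
Y\in E(B),\quad Y^\gamma=-Y\quad\Longrightarrow\quad 2Y\in\Z P+E(B)_\tors .
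\end{equation}

We apply \eqref{eq:line} to two Heegner points.
First take $d=d_+(p)$. Then $B=K_\eta$, and $\gamma$ generates $\Gal(K_\eta/K)$.
So $2y_p(\eta)=aP$ modulo torsion, for some $a\in\Z$.
By hypothesis $y_p(\eta)=qR$ with $R\in E(K_\eta)$.
As $E(K_\eta)$ has no $q$-torsion, we have $R^\gamma=-R$. Applying \eqref{eq:line} to $R$, we find that $q\mid a$.

Next take $d=d_+(p_0)$.
Let $K'$ be the imaginary quadratic field of discriminant $d_+(p_0)d_-(p)=pp_0D$.
For each prime $r\mid N$ we have $\chi_{pp_0D}(r)=\chi_{-p}(r)\chi_{-p_0}(r)\chi_D(r)=1$, so $K'$ satisfies Assumption \ref{ass1}.
The extension $B/K'$ is unramified, and its character $\eta'$ is a genus character with
\[
L(E/K',\eta',s)=L(E^{(d_+(p_0))},s)\,L(E^{(d_-(p))},s).
\]
Let $Y\in E(B)$ be the $\eta'$-twisted sum of the Heegner points of conductor one attached to $K'$.
Then $Y^\gamma=-Y$, and so $2Y=bP$ modulo torsion, for some $b\in\Z$.

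Theorem \ref{thm:GZ} gives
\begin{align}
a^2\,\hat h(P)&=4C\,p\sqrt{|D|}\;L_+(p)\,L'_-(p),\label{eq:a}\\
b^2\,\hat h(P)&=4C\sqrt{pp_0|D|}\;L_+(p_0)\,L'_-(p).\label{eq:b}
\end{align}
In particular $ab\neq0$. Dividing \eqref{eq:a} by \eqref{eq:b}, we obtain
\[
\lambda_{p_0}\,a^2=\lambda_p\,b^2 .
\]
Since $q\mid a$, either $q\mid b$ or $q^2\mid\lambda_p$.
In the first case, $q^2\leq b^2\ll\sqrt p\,|L'_-(p)|$ by \eqref{eq:northcott} and \eqref{eq:b}.
In the second case, $q^2\leq|\lambda_p|\ll\sqrt p\,|L_+(p)|$.
\end{proof}

\subsection{Non-vanishing for most primes}

\begin{prop}\label{prop:even}
Assume Condition \ref{cond}, and put $\beta=\alpha-\frac14>0$.
For all but $O(X^{1-\beta/2})$ of the primes $p\leq X$ in $\cP(u,v)$, we have $y_p(\chi)\neq0$ for every character $\chi$ of $G$ of even order.
\end{prop}

\begin{proof}
By \eqref{eq:moment} and a dyadic decomposition, the inequality
\begin{equation}\label{eq:small}
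|L_+(p)|+|L'_-(p)|\leq p^{\beta}
\end{equation}
fails for only $O(X^{1-\beta/2})$ primes $p\leq X$ in the progression.
Let $p\in\cP(u,v)$ be large and satisfy \eqref{eq:small}.

Condition \ref{cond} and Theorem \ref{thm:GZ} give $y_p(\eta)\neq0$.
Let $\chi$ have order $2q$, with $q$ a prime factor of $m$.
If $y_p(\chi)=0$, then Lemmas \ref{lem:modq} and \ref{lem:index} give $q^2\ll p^{1/2+\beta}$.
This is impossible for large $p$, because $q^2\geq m^{2\alpha}\gg p^{1/2+2\beta}$.
The remaining characters of even order are covered by Proposition \ref{prop:composite}.
\end{proof}

\section{The curves $y^2=x^3-n^2x$}\label{sec:6}

In this section we prove Theorem \ref{thm:1}.
For an odd square-free integer $k>0$, let $E_k$ be the curve $y^2=x^3-k^2x$.
It has conductor $32k^2$, it has complex multiplication by $\Z[\sqrt{-1}]$, and it is isomorphic to its twist by $\Q(\sqrt{-1})$.
We put $r(k)=\ord_{s=1}L(E_k,s)$. It is classical that $r(1)=0$.

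\subsection{Genus theory}

For a square-free integer $d>0$, let $g(d)$ be the number of squares in the class group $\Cl(\Q(\sqrt{-d}))$.
For $k>1$, set
\[
S(k)=\sum g(d_0)g(d_1)\cdots g(d_i),
\]
where the sum runs over the unordered factorizations $k=d_0d_1\cdots d_i$ $(i\geq0)$ into factors greater than $1$, at most one of which is not congruent to $1$ modulo $8$.
We need the following cases of \cite[Theorems 1.1 and 1.2]{TYZ}.

\begin{thm}[Tian--Yuan--Zhang]\label{thm:TYZ}
Let $k>1$ be odd and square-free.
\begin{enumerate}
\item If $k\equiv1,3\bmod8$ and $S(k)$ is odd, then $r(k)=0$.
\item If $k\equiv5,7\bmod8$ and $S(k)$ is odd, then $r(k)=1$.
\item If $k=p_1p_2$ with primes $p_1\equiv7$ and $p_2\equiv3\bmod8$, and $g(p_1)g(p_2)$ is odd, then $r(k)=1$.
\end{enumerate}
\end{thm}

That the integers in (3) are congruent numbers was proved earlier by Monsky \cite{Monsky}.

\begin{lem}\label{lem:genus}
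Let $p$ and $p'$ be distinct primes, both congruent to $3$ modulo $8$ and both squares modulo $7$. Then
\[
r(p)=r(pp')=0,\qquad r(7)=r(7p)=r(7pp')=1 .
\]
\end{lem}

\begin{proof}
By Gauss's genus theory, $g(7)$ and $g(p)$ are odd.
This gives the values of $r(p)$, $r(7)$ and $r(7p)$.

For the other two values we use the criterion of R\'edei and Reichardt \cite{RR}.
It says that $g(d)$ is even if and only if the discriminant of $\Q(\sqrt{-d})$ is a product $\Delta_1\Delta_2$ of two coprime fundamental discriminants different from $1$, such that every prime dividing $\Delta_1$ splits in $\Q(\sqrt{\Delta_2})$ and vice versa.

The discriminant of $\Q(\sqrt{-pp'})$ is $(-4)(-p)(-p')$, and in any factorization one factor is $-4$, $-p$ or $-p'$.
The prime $p$ is inert in $\Q(\sqrt{-1})$, and $2$ is inert in $\Q(\sqrt{-p})$ and in $\Q(\sqrt{-p'})$.
Hence $S(pp')=g(pp')$ is odd, and $r(pp')=0$.

The discriminant of $\Q(\sqrt{-7pp'})$ is $(-7)(pp')$.
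The primes $p$ and $p'$ split in $\Q(\sqrt{-7})$, and $7$ splits in $\Q(\sqrt{pp'})$. So $g(7pp')$ is even.
The only divisor of $7pp'$ which is greater than $1$ and congruent to $1$ modulo $8$ is $pp'$. Therefore
\[
S(7pp')=g(7pp')+g(7)g(pp')\equiv1 \mod 2,
\]
and $r(7pp')=1$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:1}}

Let $E=E_n$ and $K=\Q(\sqrt{-7})$.
The primes dividing $N=32n^2$ split in $K$, so Assumptions \ref{ass1} and \ref{ass2} hold.
Put $v=112n$, and choose $u>0$ with
\[
u\equiv3\bmod16,\qquad u\equiv4\bmod7,\qquad u\equiv-1\bmod n .
\]
Then $(u,v)$ is admissible.

Let $p\equiv u\bmod v$ be a prime.
The twists of $E$ by $-7$, $-p$ and $7p$ are $E_{7n}$, $E_{np}$ and $E_{7np}$.
Whether $n$ is $1$ or a prime, Lemma \ref{lem:genus} gives
\[
r(n)+r(7n)=1,\qquad r(np)+r(7np)=1 .
\]
The first equality says that $L'(E/K,1)\neq0$, and the second is Condition \ref{cond}.
Moreover $a_p=0$, since $p\equiv3\bmod4$. Thus $a_p-2$ has no odd prime factor.

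By Theorem \ref{thm:HB} and Propositions \ref{prop:odd} and \ref{prop:even}, there are $\gg X/(\log X)^2$ primes $p\leq X$ such that $y_p(\chi)\neq0$ for all characters $\chi$ of $G$.
For these primes, $y_p$ generates the regular representation of $G$, which means that its conjugates are linearly independent.

Every non-trivial character of $G$ has exact conductor $p$.
Hence $L'(E/K,\chi,1)\neq0$ for all $\chi$, by Theorem \ref{thm:GZ}.
All the root numbers are $-1$, so each factor of $L(E/K[p],s)=\prod_\chi L(E/K,\chi,s)$ has a simple zero at $s=1$.
The assertions on the rank and the Tate--Shafarevich group follow from Theorem \ref{thm:Kol}. \qed

\section{Other curves}\label{sec:7}

For a general curve we do not know whether Condition \ref{cond} can be satisfied, and we use only Proposition \ref{prop:odd}.
When $p\equiv3\bmod4$, the characters of $\Gal(K[p]^\circ/K)$ are the characters of $G$ of odd order.
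If $y_p(\chi)\neq0$ for all of them, then the conjugates of $y_p^\circ$ are linearly independent, and $\rank E(K[p]^\circ)=(p-1)/2$ by Theorem \ref{thm:Kol}.

\begin{lem}\label{lem:class}
Let $d\neq1,12$ be a fundamental discriminant prime to $D$.
Then there is an admissible pair $(u,v)$ with $d\mid v$ and $\chi_d(u)=-1$.
\end{lem}

\begin{proof}
Let $v$ be $16$ times the product of the odd primes dividing $NDd$.
We choose $u$ by the Chinese remainder theorem.
We require $u\equiv3\bmod4$, and $u\not\equiv0,1\bmod r$ for each odd prime $r\mid v$.
We also require $u\equiv4\bmod\ell$ if $\ell$ is odd, and $u\equiv3\bmod8$ if $\ell=2$.
Any such pair $(u,v)$ is admissible.

If $d$ has a prime factor $r\geq5$, then $u \bmod r$ may be taken to be either $4$ or a non-residue, and one of these choices gives $\chi_d(u)=-1$.
Otherwise $d\in\{-3,-4,\pm8,\pm24\}$.
For $d=-3$ and $d=-4$, the requirements already force $\chi_d(u)=-1$.
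If $8\mid d$, then $\ell$ is odd, and one of the choices $u\equiv3$ or $7\bmod8$ works.
\end{proof}

\subsection{Curves with complex multiplication}

\begin{proof}[Proof of Theorem \ref{thm:2}]
Let $d<0$ be the discriminant of the CM field of $E$.
Its prime factors divide $N$, so $d$ is prime to $D$.
Take $(u,v)$ as in Lemma \ref{lem:class}.
Every prime $p\equiv u\bmod v$ is inert in the CM field, and hence $a_p=0$.
So Proposition \ref{prop:odd} applies to all large $p\in\cP(u,v)$, and Theorem \ref{thm:HB} gives the count.
\end{proof}

\subsection{Families of quadratic twists}

\begin{proof}[Proof of Theorem \ref{thm:3}]
Let $E$ and $E^{(d)}$, with $d\neq1$, be two of the twists under consideration.
Both have good reduction at $\ell$, so $d$ is prime to $D$.
Suppose that $d\neq12$, and take $(u,v)$ as in Lemma \ref{lem:class}.
This pair is admissible for both curves.

Let $p\in\cP(u,v)$ be large, and let $q$ be the smallest prime factor of $(p-1)/2$.
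We have $a_p(E^{(d)})=-a_p(E)$.
The odd prime $q$ cannot divide both $a_p(E)-2$ and $-a_p(E)-2$.
Hence Proposition \ref{prop:odd} applies at $p$ to at least one of the two curves.
Since $\cP(u,v)$ is infinite, at least one of them satisfies the conclusion of the theorem.

Consequently, any two distinct exceptional twists differ by the twist by $\Q(\sqrt3)$. So there are at most two of them.
\end{proof}

\end{document}
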